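\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title[Localization for the polymer transfer operator]{Anderson localization for the transfer operator of the continuum directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential localization, on long intervals, of the eigenfunctions of the transfer operator of the continuum directed random polymer. This is the period map of the heat equation with a time-periodic white noise potential. The result holds for every period and throughout the spectrum, and the localization length is given by an exact formula. We also show that the spectral measure on a half-line is a gamma process.
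\end{abstract}

\maketitle

\section{Introduction}

In \cite{AKQ} Alberts, Khanin and Quastel constructed the continuum directed random polymer from the Green's function $Z(s,x;t,y)$ of the stochastic heat equation
\[
 \partial_tZ=\tfrac12\partial_y^2Z+Z\dot W,\qquad Z(s,x;s,\cdot)=\delta_x,
\]
where $\dot W$ is space-time white noise. Fix $T>0$ and let $K(x,y)=Z(0,x;T,y)$. The \emph{transfer operator} on $[0,L]$ is
\begin{equation}\label{eq:op}
 \psi\mapsto\int_0^LK(\cdot,y)\psi(y)\rd y .
\end{equation}
It is not self-adjoint. However, its kernel is strictly totally positive \cite{LW,AJRS}, so it has simple positive eigenvalues $\lambda_j=e^{s_j}$, $s_1>s_2>\cdots$. We write $\psi_j$ and $\varphi_j$ for the right and left eigenfunctions, normalised by
\[
 \int_0^L\psi_j\varphi_j\rd x=1,\qquad \psi_j(L)=\varphi_j(L)>0 .
\]

If the noise is repeated with period $T$, then $K$ is the period map of the resulting parabolic equation. The Fredholm determinant $\prod_j(1+u\lambda_j)$ is also the grand partition function of non-intersecting polymers which close up after one period. This is the model of flux lines in a disordered plane studied by replica methods in \cite{Ka,EK}. The lattice version of \eqref{eq:op} was recently put forward as a random matrix ensemble of independent interest by Mu, Saberi and Kardar \cite{MSK}, who studied its eigenvalues numerically; see also \cite{MSMK}.

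We ask whether the eigenfunctions are localized as $L\to\infty$, and on what length scale. The answer involves only the one-point law of the equation. Let
\[
 Q(s)=\E\exp\big(-e^{-s}K(0,0)\big).
\]
By \cite{ACQ} (see also \cite{BG}), $Q(s)$ is the Fredholm determinant $\det(1-\mathcal A_s)$ on $L^2(0,\infty)$, where
\begin{equation}\label{eq:ACQ}
 \mathcal A_s(x,y)=\int_\R\frac{\Ai(x+r+\zeta)\Ai(y+r+\zeta)}{1+e^{-\gamma r}}\rd r,\qquad
 \gamma=(T/2)^{1/3},\quad\zeta=\frac{s+T/24}{\gamma}.
\end{equation}
We will see that $Q$ is entire and has no zeros on the line $\operatorname{Im}s=-\pi$. For $s\in\R$ define
\begin{equation}\label{eq:ell}
 N(s)=\frac1\pi\operatorname{Im}\frac{Q'(s-i\pi)}{Q(s-i\pi)},\qquad
 \ell(s)=-\frac{N'(s)}{2N(s)} .
\end{equation}
Our main result is that the eigenfunctions are localized, with localization length $1/\ell$.

\begin{theorem}\label{thm:main}
For every $T>0$ the functions $N$ and $\ell$ are real analytic and strictly positive on $\R$. There are random points $x_j=x_j(L)\in[0,L]$ with the following properties as $L\to\infty$.
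\begin{itemize}
\item[(a)] Let $I$ be a compact interval and let $\eps>0$. With probability tending to one, all but at most $\eps L$ of the indices $j$ with $s_j\in I$ satisfy
\begin{align*}
 \max\big(|\psi_j(x)|,|\varphi_j(x)|\big)&\le e^{-\ell(s_j)|x-x_j|+\eps L}\quad\text{for all }x\in[0,L],\\
 \min\big(|\psi_j(x)|,|\varphi_j(x)|\big)&\ge e^{-\ell(s_j)|x-x_j|-\eps L}\quad\text{for }x\in\{0,L\}.
\end{align*}
\item[(b)] The measure $L^{-1}\sum_j\delta_{(s_j,x_j/L)}$ converges vaguely in probability to $-N'(s)\rd s\rd x$ on $\R\times[0,1]$.
\end{itemize}
\end{theorem}

The lower bound shows that the rate $\ell$ cannot be improved. The theorem is a statement on the exponential scale $L$. We do not control every single eigenfunction, nor do we construct eigenfunctions on the whole line.

For potentials that do not depend on time, localization in one dimension goes back to \cite{GMP}, and the white noise case is described in detail by Dumaz and Labb\'e \cite{DL}. In that case the density of states and the localization length are given by Airy functions \cite{FL,Ha,DG}. Those formulae obey the second relation in \eqref{eq:ell}, and correspond formally to the limit $T\to0$. For time-periodic Schr\"odinger equations, localization is proved in \cite{SW,DH} by perturbing a static operator that is already localized. Here there is no small parameter, and neither the spectral theorem nor a finite-dimensional transfer matrix in $x$ is available. We know of no earlier localization result for the eigenfunctions of \eqref{eq:op}.

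Theorem \ref{thm:main} will be deduced from two exact results on the boundary values
\[
 w_j^-=\psi_j(0)\varphi_j(0),\qquad w_j^+=\psi_j(L)\varphi_j(L).
\]
These are positive, so we may write $w_j^\pm=\sqrt{P_j}\,e^{\pm\theta_j}$.

\begin{theorem}\label{thm:GIG}
Let $L>0$. Conditionally on $(s_j,P_j)_{j\ge1}$ the variables $\theta_j$ are independent, and $\theta_j$ has density proportional to $\exp(-2\sqrt{P_j}\cosh\theta)$.
\end{theorem}

Let $K_+^n$ be the $n$-fold composition of $K$ over $[0,\infty)$.

\begin{theorem}\label{thm:gamma}
Almost surely there is a unique measure $\mu$ on $\R$ with $\int e^{ns}\mu(\mathrm ds)=K_+^n(0,0)$ for all $n\ge1$, and it is the vague limit of $\sum_jw_j^-\delta_{s_j}$ as $L\to\infty$. It is a gamma process: for measurable $f\ge0$,
\begin{equation}\label{eq:gamma}
 \E e^{-\mu(f)}=\exp\Big(-\int_\R\log(1+f(s))N(s)\rd s\Big).
\end{equation}
In particular $\mu$ is pure point, and the positions and weights of its atoms form a Poisson process of intensity $N(s)\rd s\;w^{-1}e^{-w}\rd w$.
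\end{theorem}

Both theorems come from an integration by parts formula, Theorem \ref{thm:ibp}. It expresses the effect of translating the noise through a quadratic bracket, which is the continuum form of the Poisson bracket for planar networks of Gekhtman, Shapiro and Vainshtein \cite{GSV}. When the bracket vanishes, the formula reduces to shift invariance of the kind found in \cite{BGW}. A related formula for the KPZ fixed point was obtained by Gu, Quastel and Xian \cite{GQX}. Under this bracket the traces of powers of $K$ generate Toda flows, which fix the eigenvalues and rescale the weights $w_j^\pm$, as in Moser's solution \cite{Mo}. Gamma distributed spectral weights are familiar from the tridiagonal models of \cite{DE}. To pass from boundary values to decay rates we use a formula of Thouless type \cite{Th}, together with an average over the position of the boundary in the spirit of Kotani \cite{Ko}. Total positivity takes the place of self-adjointness throughout.

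Section \ref{sec:prelim} collects facts about $K$ and about totally positive kernels. Integration by parts is established in Section \ref{sec:ibp}. We prove Theorem \ref{thm:GIG} in Section \ref{sec:GIG}, Theorem \ref{thm:gamma} in Section \ref{sec:gamma} and Theorem \ref{thm:main} in Section \ref{sec:loc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Green's Function}

Let $p_t$ be the heat kernel and let $\bar K(x,y)=K(x,y)/p_T(x-y)$. We use the following facts from \cite{AJRS}. The field $\bar K$ is continuous, positive and stationary on $\R^2$. Its law is invariant under $(x,y)\mapsto(-x,-y)$ and $(x,y)\mapsto(y,x)$. The suprema of $\bar K$ and $1/\bar K$ over a unit square have moments of all orders. By the Borel--Cantelli lemma there is therefore a finite random $C_0$ such that
\begin{equation}\label{eq:growth}
 \bar K(x,y)^{\pm1}\le C_0(1+|x|+|y|)^{1/2},\qquad x,y\in\R .
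\end{equation}
We write $\tau_c$ for the spatial shift of the noise, so that $\tau_cK(x,y)=K(x+c,y+c)$. This flow is mixing.

Put $K[\x;\y]=\det[K(x_i,y_k)]_{i,k=1}^n$. Lun and Warren \cite{LW} proved that almost surely $K[\x;\y]>0$ for all $n$ and all strictly increasing $\x,\y\in\R^n$. Another proof is given in \cite{AJRS}. The rest of this section is deterministic.

\subsection{Totally Positive Kernels}

A matrix or kernel is totally non-negative if all its minors are non-negative. Such a matrix has the following properties, see \cite{Pi10}. Its eigenvalues are non-negative, and they interlace with those obtained by deleting the last row and column. Its Schur complement with respect to an invertible trailing block is totally non-negative. Its determinant is at most the product of two complementary principal minors (Fischer's inequality).

On an interval $[a,b]$, the Fredholm determinant and its first minor are
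\[
 D_{ab}(u)=\sum_{n\ge0}u^n\int K[\z;\z]\rd\z,\qquad
 D_{ab}(x,y;u)=\sum_{n\ge0}u^n\int K[x,\z;y,\z]\rd\z,
\]
where the integrals are over $a<z_1<\dots<z_n<b$. Their ratio $R_{ab}(x,y;u)=D_{ab}(x,y;u)/D_{ab}(u)$ is the kernel of $K(1+uK)^{-1}$. Fischer's inequality gives
\begin{equation}\label{eq:sub}
 D_{ab}(u)\le D_{ac}(u)D_{cb}(u),\qquad a<c<b,\quad u>0 .
\end{equation}

\begin{lemma}\label{lem:TN}
\begin{itemize}
\item[(a)] For any continuous totally non-negative kernel, the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ on $[a,b]$ are non-negative and non-decreasing in $b$. The Fredholm determinant is $\prod_j(1+u\lambda_j)$, and $\sum_j\lambda_j$ is the integral of the kernel along the diagonal.
\item[(b)] Let $\x,\y\in[b,\infty)^n$ be strictly increasing and let $\hat K(z,z')=K[z,\x;z',\y]/K[\x;\y]$. Then $\hat K$ is totally non-negative on $[a,b]^2$ and $\hat K(z,z)\le K(z,z)$. Its eigenvalues satisfy $\hat\lambda_j\le\lambda_j$, and $\hat\lambda_j\ge\lambda_{j+1}$ if $n=1$.
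\end{itemize}
\end{lemma}

\begin{proof}
Discretise the kernel by Riemann sums. The determinants converge locally uniformly in $u$, so the ordered eigenvalues converge by Hurwitz's theorem. Interlacing then gives the monotonicity in $b$.

A limit of polynomials with negative zeros has the form $e^{cu}\prod_j(1+u\lambda_j)$, where $c=\lim_{u\to\infty}u^{-1}\log D_{ab}(u)\ge0$. By \eqref{eq:sub}, $c$ is at most the sum of the corresponding constants $c_J$ over the intervals $J$ of a partition. Now $c_J^2/2$ is at most the coefficient of $u^2$ in $D_J$. This coefficient is $o(|J|^2)$ uniformly, because the kernel is uniformly continuous. Hence $c=0$, which proves (a).

For (b), the first two assertions follow from the matrix facts above. For the eigenvalues it suffices to eliminate one row and column at a time. Multiply the last row of the matrix by $t$ and let $t\to\infty$. All eigenvalues except the largest converge to those of the Schur complement, and for each $t$ they interlace with those of the leading block.
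\end{proof}

\begin{lemma}\label{lem:mono}
For strictly increasing $\x,\y\in\R^n$, the ratio $K[\x;\y]/K(x_1,y_1)$ is non-increasing in $x_1$. The ratios $K[\x;\y]/K(x_n,y_n)$ and $K[\x;\y]/K(x_1,y_n)$ are non-decreasing in $y_n$.
\end{lemma}

\begin{proof}
Let $g_k(x)=K[x,x_2,\dots,x_k;y_1,\dots,y_k]$. For $x<x'<x_2$ the three-term Pl\"ucker relation shows that $g_k(x)g_{k-1}(x')-g_k(x')g_{k-1}(x)$ equals
\[
 K[x_2,\dots,x_k;y_1,\dots,y_{k-1}]\;K[x,x',x_2,\dots,x_{k-1};y_1,\dots,y_k]>0 .
\]
So each $g_k/g_{k-1}$ is decreasing, and hence so is $g_n/g_1$. The second assertion follows by transposition and reflection. The third follows from the second, since $K(x_n,y)/K(x_1,y)$ is non-decreasing in $y$.
\end{proof}

\subsection{Boundary Spectral Measures}

The theorem of Kellogg and Gantmacher, see \cite{Pi96}, states that the eigenvalues of $K$ on $[a,b]$ are positive and algebraically simple, that $\psi_n$ has exactly $n-1$ zeros in $(a,b)$, and that $\det[\psi_i(x_k)]_{i,k\le n}\ne0$ for $x_1<\dots<x_n$ in $(a,b)$. The last statement extends to $[a,b]$, because this determinant is an eigenfunction of the positive kernel $K[\x;\y]$. The same holds for the $\varphi_n$. With $\int_a^b\psi_j\varphi_j=1$, put
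\[
 w_j^-=\psi_j(a)\varphi_j(a),\quad w_j^+=\psi_j(b)\varphi_j(b),\quad
 \mu_{ab}^\pm=\sum_jw_j^\pm\delta_{s_j},\quad d_j=\prod_{k\ne j}(1-e^{s_k-s_j}).
\]
Taking the residue of $R_{ab}$ at $u=-e^{-s_j}$ gives
\begin{equation}\label{eq:res}
 D_{ab}(x,y;-e^{-s_j})=\lambda_jd_j\,\psi_j(x)\varphi_j(y).
\end{equation}

\begin{lemma}\label{lem:w}
We have $w_j^\pm>0$ and $\partial_bs_j=w_j^+$. There is a $c\ge0$ such that
\begin{equation}\label{eq:weyl}
 R_{ab}(b,b;u)=c+\sum_j\frac{\lambda_jw_j^+}{1+u\lambda_j},\qquad u\ge0 .
\end{equation}
In particular the iterated kernels on $[a,b]$ satisfy $K^n(b,b)=\sum_j\lambda_j^nw_j^+$ for $n\ge2$. The analogous expansions hold at $a$.
\end{lemma}

\begin{proof}
For this proof, choose the signs of the eigenfunctions so that all the determinants $\det[\psi_i(x_k)]$ and $\det[\varphi_i(x_k)]$ are positive. Andr\'eief's identity and biorthogonality give $\int\psi_n\varphi_n>0$. Taking for the $x_k$ the zeros of $\psi_n$ together with one endpoint shows that $\psi_n(b)>0$ and $(-1)^{n-1}\psi_n(a)>0$. The same holds for $\varphi_n$, so $w_n^\pm>0$. Since $\partial_bD_{ab}(u)=uD_{ab}(b,b;u)$, the implicit function theorem and \eqref{eq:res} give $\partial_bs_j=w_j^+$.

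Let $n_b(\lambda)$ be the number of eigenvalues on $[a,b]$ that exceed $\lambda$. Then
\begin{equation}\label{eq:count}
 \log D_{ab}(u)=u\int_0^\infty\frac{n_b(\lambda)}{1+u\lambda}\rd\lambda .
\end{equation}
As $h\downarrow0$, the positive measures $h^{-1}(n_{b+h}-n_b)\rd\lambda$ have bounded support and total mass tending to $K(b,b)$. Away from $0$ they converge to $\sum_j\lambda_jw_j^+\delta_{\lambda_j}$. Differentiating \eqref{eq:count} in $b$ therefore gives \eqref{eq:weyl}, and expanding in $u$ gives the formula for $K^n(b,b)$.
\end{proof}

\section{Integration by Parts}\label{sec:ibp}

Call $F$ \emph{cylindrical} if it is a $C^1$ function, with polynomially bounded derivatives, of finitely many values of $K$. Define
\begin{equation}\label{eq:bracket}
 \{K(x_1,y_1),K(x_2,y_2)\}=\tfrac12\big(\sgn(x_2-x_1)+\sgn(y_2-y_1)\big)K(x_1,y_2)K(x_2,y_1),
\end{equation}
and extend this bracket to cylindrical variables by the chain rule in each argument.

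\begin{theorem}\label{thm:ibp}
For cylindrical $F$ and $G$ and all $c\in\R$,
\[
 \E[G\,\tau_cF]-\E[GF]=\int_0^c\E\{\tau_vF,G\}\rd v .
\]
\end{theorem}

We prove this by smoothing the noise in space. Let $\chi$ be a smooth even probability density supported in $[-\frac12,\frac12]$, and put $\chi_\eps=\eps^{-1}\chi(\cdot/\eps)$ and $r_\eps=\chi_\eps*\chi_\eps$. Define
\[
 Z^\eps(s,x;t,y)=p_{t-s}(x-y)\,\mathbf E\exp\Big(\int_s^t\!\!\int_\R\chi_\eps(X_v-z)\,W(\mathrm dv,\mathrm dz)-\tfrac12(t-s)r_\eps(0)\Big),
\]
where $\mathbf E$ averages over a Brownian bridge $X$ from $(s,x)$ to $(t,y)$. Then $Z^\eps\to Z$ in every $L^p(\Omega)$ \cite{BC}. For fixed $\eps$, the field $Z^\eps$ is smooth in $x$ and $y$ in every $L^p(\Omega)$. Let $K^\eps=Z^\eps(0,\cdot\,;T,\cdot)$.

If $X,X'$ are independent bridges of duration $t\le T$ with arbitrary endpoints, and $h\ge0$, then
\begin{equation}\label{eq:kac}
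 \mathbf E\Big(\int_0^th(X_v-X'_v)\rd v\Big)^n\le(C\|h\|_1)^n\sqrt{n!}.
\end{equation}
Indeed, bound the joint density of $X-X'$ at $n$ ordered times by its maximum, and integrate over the simplex.

\begin{lemma}\label{lem:grad}
Let $Y^\eps(z)=Z^\eps(0,x;t,z)/p_t(x-z)$. Then $\|Y^\eps(z)\|_2\le C$. The quantity $\eta_\eps(t)=\eps\|\partial_zY^\eps(z)\|_2$ does not depend on $x$ or $z$, is bounded, and tends to $0$ as $\eps\to0$ for each $t\le T$.
\end{lemma}

\begin{proof}
With $\beta$ a bridge from $0$ to $0$,
\[
 \E[Y^\eps(z)Y^\eps(z+y)]=\mathbf E\exp\int_0^tr_\eps\big(yv/t+\sqrt2\beta_v\big)\rd v .
\]
By \eqref{eq:kac} the $k$th derivative of the right hand side in $y$ is $O(\eps^{-k})$. Hence $\|\partial_z^kY^\eps\|_2\le C\eps^{-k}$ for $k\le2$. For $\delta>0$, Taylor's formula gives
\[
 \eta_\eps(t)\le\delta^{-1}\|Y^\eps(z+\delta\eps)-Y^\eps(z)\|_2+C\delta .
\]
The convergence of $Y^\eps(z)$ in $L^2$ is uniform in $z$ by shear invariance, and its limit is $L^2$-continuous. So the first term tends to $0$ with $\eps$. Now let $\delta\to0$.
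\end{proof}

Fix points with $|x_1-x_2|\ge d$ and $|y_1-y_2|\ge d$, and let $\eps\le d/2$. Constants may depend on $d$. For $0<t<T$ put
\begin{align*}
 \Psi(t;z,z')&=Z^\eps(0,x_1;t,z)Z^\eps(0,x_2;t,z'),\\
 \Phi(t;z,z')&=Z^\eps(t,z;T,y_1)Z^\eps(t,z';T,y_2).
\end{align*}
For each $t$ these two fields are independent. A star denotes the exchange of $z$ and $z'$. We write $\Psi_\pm=\frac12(\Psi\pm\Psi^*)$, $\Phi_\pm=\frac12(\Phi\pm\Phi^*)$ and $\nabla=\partial_{z'}-\partial_z$.

H\"older continuity alone would suggest that $\Psi_-$ is of order $\sqrt\eps$ when $|z-z'|\le\eps$. Its positivity as a determinant gives a better bound.

\begin{lemma}\label{lem:det}
For $|z-z'|\le\eps$ we have $\E|\Psi_-(t;z,z')|\le C\eps\,p_{t/2}\big(\frac12(z+z'-x_1-x_2)\big)$.
\end{lemma}

\begin{proof}
Switching two bridges at their first meeting preserves the product of their weights. As in \cite{OW}, it follows that the determinant $2\Psi_-$ has a deterministic sign, so $\E|\Psi_-|=|\E\Psi_-|$.

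Put $x=x_2-x_1$ and $y=z'-z$. Then $\E\Psi$ is the heat kernel in the statement multiplied by $q_t(x,y)$, where $q_t$ is the kernel of $e^{t(\partial^2+r_\eps)}$. By \eqref{eq:kac}, $q_t(x,y)\le Cp_{2t}(x-y)$. Duhamel's formula expresses $q_t(x,y)-q_t(x,-y)$ as
\[
 p_{2t}(y-x)-p_{2t}(y+x)+\int_0^t\!\!\int_\R q_{t-v}(x,w)r_\eps(w)\big(p_{2v}(y-w)-p_{2v}(y+w)\big)\rd w\rd v .
\]
Since $|x|\ge d$, the first difference is $O(\eps)$, and $q_{t-v}(x,w)\le C$ on the support of $r_\eps$. Finally, $\int_0^\infty|p_{2v}(y-w)-p_{2v}(y+w)|\rd v=\min(|y|,|w|)\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ibp}]
For a field $H(t;z,z')$ write $\langle H\rangle=\int_0^T\!\iint r_\eps(z-z')H\rd z\rd z'\rd t$. For fixed $\eps$, all such integrals below converge in $L^2(\Omega)$, because the endpoints are separated. Let $\mathcal B^\eps$ be the right hand side of \eqref{eq:bracket} with $K^\eps$ in place of $K$.

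\subsubsection*{Claim 1: $\mathcal B^\eps=\frac12\langle\Phi^*\nabla\Psi-\Psi\nabla\Phi^*\rangle$}
It suffices to test both sides against the total family $\exp(W(h)-\frac12\|h\|_2^2)$, $h\in C_c^\infty$. By the Cameron--Martin theorem and independence, this replaces $\Psi$ and $\Phi^*$ by their means $\hat\Psi$ and $\hat\Phi^*$ under the shifted noise. These are the forward fundamental solution from $(x_1,x_2)$ and the backward fundamental solution from $(y_2,y_1)$ for one and the same operator,
\[
 \tfrac12\Delta+r_\eps(z-z')+(\chi_\eps*h)(t,z)+(\chi_\eps*h)(t,z').
\]
Let $\Theta(z,z')=\int_{-\infty}^{z-z'}r_\eps$. Green's identity gives
\[
 \frac{\mathrm d}{\mathrm dt}\iint\Theta\hat\Psi\hat\Phi^*=\frac12\iint r_\eps(z-z')\big(\hat\Phi^*\nabla\hat\Psi-\hat\Psi\nabla\hat\Phi^*\big).
\]
Integrate over $(0,T)$. The left hand side becomes $\Theta(y_2,y_1)-\Theta(x_1,x_2)$ times the shifted mean of $K^\eps(x_1,y_2)K^\eps(x_2,y_1)$. This prefactor is the one in \eqref{eq:bracket}.

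\subsubsection*{Claim 2: With $\mathcal D$ the Malliavin derivative, $(\mathcal DK^\eps(x_1,y_1),\partial_z\mathcal DK^\eps(x_2,y_2))-\mathcal B^\eps\to0$ in $L^1$}
Here the inner product is that of $L^2([0,T]\times\R)$. By the definition of $Z^\eps$, $\mathcal DK^\eps(x,y)$ at time $t$ is the convolution of $\chi_\eps$ with $Z^\eps(0,x;t,\cdot)Z^\eps(t,\cdot\,;T,y)$. The inner product is therefore
\[
 \langle\partial_{z'}(\Psi\Phi)\rangle=\tfrac12\langle\nabla(\Psi\Phi)\rangle .
\]
Subtract the identity of Claim 1. Integrands that are antisymmetric in $(z,z')$ contribute nothing, and what remains is
\[
 \langle\Psi_-\nabla\Phi_++\Phi_-\nabla\Psi_+\rangle .
\]
When $|z-z'|\le\eps$, one of the two heat kernels in each term of $\nabla\Phi_+$ has an argument of modulus at least $d/4$. Lemma \ref{lem:grad} and time reversal then give $\E|\nabla\Phi_+|\le C(1+\eps^{-1}\eta_\eps(T-t))$. By independence and Lemma \ref{lem:det},
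\[
 \E|\langle\Psi_-\nabla\Phi_+\rangle|\le C\int_0^T(\eps+\eta_\eps(t))\rd t\to0 .
\]
The other term is handled by time reversal. The convergence is uniform over endpoints separated by $d$.

\subsubsection*{Conclusion}
Suppose first that the functions defining $F$ and $G$ have bounded derivatives. Let $F^\eps,G^\eps$ be the same functions of $K^\eps$. Their Malliavin derivatives have a square integrable spatial derivative. Since $\tau_c$ translates every chaos kernel, termwise differentiation of the chaos expansions gives
\[
 \frac{\mathrm d}{\mathrm dc}\E[G^\eps\tau_cF^\eps]=-\E(\mathcal DG^\eps,\partial_z\mathcal D\tau_cF^\eps)=\E(\mathcal D\tau_cF^\eps,\partial_z\mathcal DG^\eps).
\]
Apply the chain rule and Claim 2, and let $\eps\to0$. This proves the integrated identity on every compact interval of $c$ on which no coordinate used by $\tau_cF$ equals one used by $G$. Only finitely many $c$ are excluded, and both sides are continuous in $c$. The general case follows by truncation, since $K$ has moments of all orders.
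\end{proof}

\section{The Law of the Boundary Values}\label{sec:GIG}

Fix $[a,b]$ and write $\mu^\pm=\mu_{ab}^\pm$.

\begin{proposition}\label{prop:stein}
Let each of $k,f_1,\dots,f_r$ be a continuous function of compact support or the indicator of a compact interval. Let $H$ be a bounded measurable function of the eigenvalues. Let $g\in C_b^1(\R^{2r})$ be evaluated at $(\mu^\pm(f_i))_{i\le r}$, and denote its partial derivatives by $\partial_i^\pm g$. Then
\begin{equation}\label{eq:stein}
 \E\big[Hg\cdot(\mu^+(k)-\mu^-(k))\big]=\E\Big[H\sum_i\big(\mu^+(kf_i)\partial_i^+g-\mu^-(kf_i)\partial_i^-g\big)\Big].
\end{equation}
\end{proposition}

\begin{proof}
Let $t_n=\int_a^bK^n(x,x)\rd x=\sum_j\lambda_j^n$, and take $F=t_n/n$ with $n\ge2$. The derivative of $\tau_cF$ at $c=0$ is $K^n(b,b)-K^n(a,a)$. For $x,y\in[a,b]$, formula \eqref{eq:bracket} gives
\begin{align*}
 \{F,K(x,y)\}&=\frac12\int_a^b\big(\sgn(x-z)K^n(x,z)K(z,y)+\sgn(y-z)K(x,z)K^n(z,y)\big)\rd z\\
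 &=(BK-KB)(x,y),\qquad\text{where }B(x,z)=1_{\{z<x\}}K^n(x,z).
\end{align*}
Hence $\{F,K^m\}=BK^m-K^mB$. In particular
\[
 \{F,t_m\}=0,\quad\{F,K^m(b,b)\}=K^{n+m}(b,b),\quad\{F,K^m(a,a)\}=-K^{n+m}(a,a).
\]

Let $G$ be a $C_b^1$ function of finitely many of the $t_m$, $K^m(a,a)$ and $K^m(b,b)$. We claim that
\[
 \E\big[G\,(K^n(b,b)-K^n(a,a))\big]=\E\{F,G\}.
\]
Replace the integrals in $F$ and $G$ by Riemann sums and apply Theorem \ref{thm:ibp}. Let the mesh for $F$ tend to $0$. The limiting bracket is continuous in $c$, so we may differentiate at $c=0$. Then let the mesh for $G$ tend to $0$. All the terms are dominated by a polynomial in the supremum of $K$ over a compact square, which justifies these limits.

By Lemma \ref{lem:w} and linearity, \eqref{eq:stein} follows when $k$ and the $f_i$ have the form $e^{2s}q(e^s)$ with $q$ a polynomial, and $H$ is a $C_b^1$ function of finitely many $t_m$. Include in $H$ a smooth cutoff in $t_1$. On its support the eigenvalues are bounded, so the Weierstrass theorem extends the identity to continuous $q$. Dominated convergence then allows indicators and removes the cutoff. Since the $t_m$ determine the eigenvalues, a monotone class argument gives general $H$.
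\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GIG}]
Let $J_1,\dots,J_r$ be disjoint compact intervals with rational endpoints. Take $f_i=1_{J_i}$ and $k=1_{J_j}$. Let $H$ vanish unless, for each $i\le r$, the only point of the spectrum in $J_i$ is $s_i$. On this event $\mu^\pm(f_i)=w_i^\pm$. Such events depend only on the eigenvalues, and countably many of them cover the probability space.

In the variables $(P_j,\theta_j)$ we have $w_j^+\partial_j^+-w_j^-\partial_j^-=\partial_{\theta_j}$. So \eqref{eq:stein} gives
\[
 \E\big[H\big(\partial_{\theta_j}g-2\sqrt{P_j}\sinh(\theta_j)\,g\big)\big]=0
\]
for every bounded function $H$ of the eigenvalues and every compactly supported $C^1$ function $g$ of $(P_i,\theta_i)_{i\le r}$. Consider the conditional law of $\theta_j$ given all the other variables. After multiplication by $\exp(2\sqrt{P_j}\cosh\theta)$ it has zero derivative as a distribution, so it has the stated density. As this density depends only on $P_j$, conditional independence follows.
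\end{proof}

\section{The Spectral Measure on the Half-Line}\label{sec:gamma}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
We first construct a function $N$ for which \eqref{eq:gamma} holds, and then identify it with \eqref{eq:ell}.

\subsubsection*{Claim 1: The boundary measures converge}
By Lemma \ref{lem:w} there is a measure $\rho_L=c_L\delta_0+\sum_j\lambda_jw_j^-\delta_{\lambda_j}$ on $[0,\infty)$ whose $n$th moment is $K^{n+1}(0,0)$ for $n\ge0$, the composition being over $[0,L]$. These moments increase to $K_+^{n+1}(0,0)$. By \eqref{eq:growth} and the Gaussian tail of the maximum of a Brownian bridge, $K_+^n(0,0)\le(Cn)^{n/2}$ with a random $C$. Carleman's condition holds, so $\rho_L$ converges weakly almost surely to the unique measure $\rho$ with the limiting moments.

\subsubsection*{Claim 2: $\E\rho$ is given by the integrated density of states}
By \eqref{eq:sub} and the subadditive ergodic theorem, for $u>0$ the quantity $L^{-1}\log D_{0L}(u)$ converges almost surely and in $L^1$ to a constant $p(u)$. Since $\partial_b\log D_{0b}(u)=uR_{0b}(b,b;u)$, Claim 1 and reflection symmetry give
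\[
 p(u)=u\int\frac{(\E\rho)(\mathrm d\lambda)}{1+u\lambda}.
\]
Moreover $p(u)\le\E\log D_{01}(u)=o(u)$ as $u\to\infty$, by Lemma \ref{lem:TN}(a). So $\rho$ has no atom at $0$. We let $\mu$ be the image of $\lambda^{-1}\rho(\mathrm d\lambda)$ under $s=\log\lambda$.

The measures $L^{-1}n_L(\lambda)\rd\lambda$ have total mass $L^{-1}\int_0^LK(x,x)\rd x\to\E K(0,0)$. By \eqref{eq:count} they converge weakly almost surely to $\E\rho$. Their densities are non-increasing, so $\E\mu=N(s)\rd s$ for a non-increasing function $N$. Writing $\nu=-\mathrm dN$, we obtain that almost surely
\begin{equation}\label{eq:dos}
 \frac1L\sum_jg(s_j)\to\int g\rd\nu\qquad\text{for all continuous $g$ with $|g(s)|\le Ce^s$.}
\end{equation}

\subsubsection*{Claim 3: Formula \eqref{eq:gamma} holds}
Let $f\ge0$ and $k$ be continuous with compact support. Proposition \ref{prop:stein} on $[0,L]$ gives
\[
 \E\big[e^{-\mu^-(f)}\mu^-((1+f)k)\big]=\E\big[e^{-\mu^-(f)}\mu^+(k)\big].
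\]
We have $|\mu^-(k)|\le CK(0,0)$, so the convergence in Claim 1 also holds in every $L^p$. By reflection, $\tau_{-L}\mu^+(k)$ converges in every $L^p$ as well. Mixing then shows that $\mu^-$ and $\mu^+$ are asymptotically independent. Taking $k=f/(1+f)$ and letting $L\to\infty$, we obtain
\[
 \E\big[e^{-\mu(f)}\mu(f)\big]=\E\big[e^{-\mu(f)}\big]\int\frac f{1+f}\,N\rd s .
\]
Replace $f$ by $vf$ and solve the resulting differential equation in $v\in[0,1]$. This proves \eqref{eq:gamma} for such $f$, and these determine the law of $\mu$.

\subsubsection*{Claim 4: $N$ is given by \eqref{eq:ell}, and is analytic and positive}
Since $K(0,0)=\int e^r\mu(\mathrm dr)$, formula \eqref{eq:gamma} gives
\begin{equation}\label{eq:QQ}
 \frac{Q'(s)}{Q(s)}=\int\frac{N(r)}{1+e^{s-r}}\rd r=\int\log(1+e^{r-s})\,\nu(\mathrm dr).
\end{equation}
Shifting the contour in the Airy integral shows that $|\Ai(x+\zeta)|\le Ce^{-\gamma x/4}$ for $x\in\R$, locally uniformly in $\zeta\in\mathbb C$. Hence $\Ai(x+r+\zeta)(1+e^{-\gamma r})^{-1/2}$ is a Hilbert--Schmidt kernel on $(0,\infty)\times\R$, and is entire in $\zeta$. By \eqref{eq:ACQ}, $Q$ is entire.

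Identity \eqref{eq:QQ} extends to $|\operatorname{Im}s|<\pi$. Since $N$ is locally bounded, the imaginary part of \eqref{eq:QQ} stays locally bounded as $\operatorname{Im}s\downarrow-\pi$, and it tends to $\pi N$ at continuity points of $N$. So $Q'/Q$ has no pole on that line, and \eqref{eq:ell} holds. Thus $N$ is analytic. It is non-negative, non-increasing and not identically zero, so it is strictly positive.
\end{proof}

\section{Localization}\label{sec:loc}

In this section $I$ is a compact interval, and eigenvalues refer to $[0,L]$ unless stated otherwise. Errors $o(1)$ and $o(L)$ are in probability as $L\to\infty$, and are uniform over $s_j\in I$.

\subsection{A Thouless Formula}

Let $\bar w_j$ be the common conditional mean of $w_j^\pm$ given $(s_k,P_k)_{k\ge1}$, and let $\bar\mu=\sum_j\bar w_j\delta_{s_j}$. By Theorem \ref{thm:GIG},
\begin{equation}\label{eq:wbar}
 \bar w_j=\sqr{P_j}\,\frac{\int e^{\theta-2\sqrt{P_j}\cosh\theta}\rd\theta}{\int e^{-2\sqrt{P_j}\cosh\theta}\rd\theta}\sim\frac1{\log(1/P_j)}\qquad\text{as }P_j\to0 .
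\end{equation}

\begin{lemma}\label{lem:lln}
We have $\E\sum_{s_j\in I}P_j\to0$, and $\bar\mu\to N(s)\rd s$ vaguely in probability.
\end{lemma}

\begin{proof}
Divide $I$ into $m$ equal intervals $J$. Then $\sum_{s_j\in I}P_j\le\sum_J\mu^-(J)\mu^+(J)$. By the asymptotic independence shown in Section \ref{sec:gamma}, the mean of the right hand side tends to $\sum_J(\int_JN)^2=O(1/m)$. This proves the first assertion.

For continuous $f$ supported in $I$, Theorem \ref{thm:GIG} gives
\[
 \E\bar\mu(f)^2=\E[\mu^-(f)\mu^+(f)]+\E\sum_jf(s_j)^2(\bar w_j^2-P_j).
\]
The sum $\sum_{s_j\in I}\bar w_j^2$ is at most $\bar\mu(I)\max_{s_j\in I}\bar w_j$, so it tends to $0$ in probability by \eqref{eq:wbar}. It is also at most $\bar\mu(I)^2$, which is bounded in $L^2$. Hence $\E\bar\mu(f)^2\to(\int fN)^2$, while $\E\bar\mu(f)\to\int fN$.
\end{proof}

Define
\[
 \Pi_{ab}(s)=D_{ab}(a,b;-e^{-s})\,D_{ab}(b,a;-e^{-s}).
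\]
Moving one column in the definition of the first minor shows that
\begin{equation}\label{eq:pos}
 D_{ab}(a,b;-v)=\sum_{n\ge0}v^n\int K[a,\z;\z,b]\rd\z ,
\end{equation}
which has positive coefficients. The same holds for $D_{ab}(b,a;-v)$ with $K$ transposed. Hence $\log\Pi_{ab}$ is convex and decreasing. By \eqref{eq:res},
\begin{equation}\label{eq:thouless}
 \log\Pi_{0L}(s_j)=\log P_j+2s_j+2\log|d_j| .
\end{equation}

To estimate $d_j$, let $\Lambda_\eta(r)=\log|1-(1+i\eta)e^r|$ for $\eta\ge0$, and put
\[
 U_\eta(s)=\int\Lambda_\eta(r-s)\,\nu(\mathrm dr),\qquad U=U_0 .
\]
By \eqref{eq:QQ}, $U(s)=\operatorname{Re}(Q'/Q)(s-i\pi)$ is analytic. Dini's theorem shows that $U_\eta\downarrow U$ locally uniformly as $\eta\downarrow0$. For $\eta>0$ the function $\Lambda_\eta(r)$ is Lipschitz in $e^r$, and \eqref{eq:dos} gives
\begin{equation}\label{eq:Lam}
 \frac1L\sum_k\Lambda_\eta(s_k-s)\to U_\eta(s)\quad\text{almost surely, uniformly for }s\in I .
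\end{equation}
Since $\log|d_j|=\sum_{k\ne j}\Lambda_0(s_k-s_j)$ and $\Lambda_0\le\Lambda_\eta$, it follows that
\begin{equation}\label{eq:env}
 \log|d_j|\le LU(s_j)+o(L).
\end{equation}

The reverse inequality can fail when eigenvalues cluster. Given $\eps>0$, call $j$ \emph{bad} on $[0,b]$ if $s_j\in I$ and $\log|d_j|<b(U(s_j)-\eps)$. Let
\[
 \beta(b)=\E\sum_{j\text{ bad}}\bar w_j=\E\sum_{j\text{ bad}}w_j^+ ,
\]
where all quantities refer to $[0,b]$.

\begin{lemma}\label{lem:cluster}
We have $\int_{L-1}^L\beta(b)\rd b\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Write $s_j(b)$ for the logarithms of the eigenvalues on $[0,b]$, and fix $h\in(0,1)$. The number of curves $s_j(\cdot)$ that cross level $s$ during $[L-h,L]$ is $\xi(s)=n_L(e^s)-n_{L-h}(e^s)$. Since $\mathrm ds_j=w_j^+\rd b$,
\begin{equation}\label{eq:cross}
 \int_{L-h}^L\sum_{j\text{ bad}}w_j^+\rd b\le2\int_I(\xi-1)_+\rd s+|\mathcal S| .
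\end{equation}
Here $\mathcal S$ is the set of $s\in I$ for which $\xi(s)=1$ and the crossing index is bad at the time of crossing.

Let $\hat K(z,z')=K[z,L;z',L]/K(L,L)$, and let $\hat n_b$ be its counting function on $[0,b]$. Lemma \ref{lem:TN} gives $n_L\le1+\hat n_L$, $\hat n_{L-h}\le n_{L-h}$ and $\hat n_{L-h}\le\hat n_L$. Therefore $(\xi-1)_+\le\hat n_L-\hat n_{L-h}$, and
\[
 \int_I(\xi-1)_+\rd s\le C\int_0^\infty(\hat n_L-\hat n_{L-h})\rd\lambda=C\int_{L-h}^L\hat K(z,z)\rd z .
\]
The mean of the last integral does not depend on $L$. It is $o(h)$ as $h\to0$, because $\hat K(L,L)=0$.

Now suppose that $\xi(s)=1$ and $s_j(b)=s$. Then $s_k(b)\ge s_k(L-h)>s$ for $k<j$, and $s_k(b)\le s_k(L)\le s$ for $k>j$. The function $\Gamma=\Lambda_\eta-\Lambda_0\ge0$ is increasing on $(-\infty,0)$ and decreasing on $(0,\infty)$. Hence
\[
 \sum_{k\ne j}\Gamma(s_k(b)-s)\le V(s):=\sum_k\big(\Gamma(s_k(L-h)-s)+\Gamma(s_k(L)-s)\big).
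\]
By \eqref{eq:Lam}, for large $L$ every $s\in\mathcal S$ has $V(s)\ge\eps L/2$. By \eqref{eq:dos}, $L^{-1}\int_IV\to2\int_I(U_\eta-U)$. Markov's inequality, followed by $\eta\to0$, shows that $|\mathcal S|\to0$ almost surely, and hence in mean.

Thus the upper limit in $L$ of the mean of \eqref{eq:cross} is $o(h)$. Split $[L-1,L]$ into intervals of length $h$ and let $h\to0$.
\end{proof}

\subsection{The Decay Rate}

\begin{proposition}\label{prop:rate}
Uniformly on compact sets, $L^{-1}\log\Pi_{0L}\to2(U-\ell)$ in probability. Moreover $\ell>0$ everywhere.
\end{proposition}

\begin{proof}
By monotonicity it suffices to fix $s$. For a compact interval $J$ of positive length let $\kappa_J=\nu(J)/\int_JN$. This is positive because $N$ is analytic and not constant. As $J$ shrinks to $s$, $\kappa_J\to2\ell(s)$.

Let $J=[s-\delta,s]$. It contains $L\nu(J)+o(L)$ of the $s_j$, and by Lemma \ref{lem:lln} their weights $\bar w_j$ sum to $\int_JN+o(1)$. Take the one with the smallest weight. By \eqref{eq:wbar} it has $\log(1/P_j)\ge L\kappa_J-o(L)$. Then \eqref{eq:thouless} and \eqref{eq:env} give
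\[
 \log\Pi_{0L}(s)\le\log\Pi_{0L}(s_j)\le L\big(2\max_JU-\kappa_J\big)+o(L).
\]
Letting $\delta\to0$ proves the upper bound.

For the lower bound take $I=J=[s,s+\delta]$. By Lemma \ref{lem:cluster} we can choose deterministic lengths $L'\le L$ with $L-L'\to0$ and $\beta(L')\to0$. On $[0,L']$, the indices with $s_j\in J$ that are not bad have total weight $\int_JN+o(1)$, and there are at most $L\nu(J)+o(L)$ of them. The one with the largest weight has $\log(1/P_j)\le L\kappa_J+o(L)$, so
\[
 \log\Pi_{0L'}(s)\ge\log\Pi_{0L'}(s_j)\ge L\big(2\min_JU-2\eps-\kappa_J\big)-o(L).
\]
By \eqref{eq:pos} and Lemma \ref{lem:mono}, the ratio $\Pi_{0b}(s)/(K(0,b)K(b,0))$ is non-decreasing in $b$. Together with \eqref{eq:growth} and $L-L'\to0$, this gives $\log\Pi_{0L}(s)\ge\log\Pi_{0L'}(s)-o(L)$. Now let $\eps,\delta\to0$.

The limit $2(U-\ell)$ is convex. Suppose that $\ell(s)=0$. As $\ell\ge0$, we have $\ell''(s)\ge0$, and the density of $\nu$ vanishes to second order at $s$. We may then differentiate \eqref{eq:QQ} twice and pass to the line $\operatorname{Im}s=-\pi$ by dominated convergence. This gives
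\[
 U''(s)=-\int\frac{\nu(\mathrm dr)}{4\sinh^2((r-s)/2)}<0,
\]
which contradicts the convexity of $U-\ell$.
\end{proof}

Let $x_j$ be the point of $[0,L]$ nearest to $L\big(\frac12+\theta_j/\log(1/P_j)\big)$.

\begin{proposition}\label{prop:ends}
Theorem \ref{thm:main}(b) holds. Moreover, all but $o(L)$ of the indices with $s_j\in I$ satisfy
\[
 |d_j|=e^{LU(s_j)+o(L)},\qquad w_j^-=e^{-2\ell(s_j)x_j+o(L)},\qquad w_j^+=e^{-2\ell(s_j)(L-x_j)+o(L)} .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:thouless}, \eqref{eq:env} and Proposition \ref{prop:rate}, every $s_j\in I$ has $\log(1/P_j)\le2\ell(s_j)L+o(L)$. Equivalently, $2\ell(s_j)L\bar w_j\ge1-o(1)$. On the other hand, Lemma \ref{lem:lln} and \eqref{eq:dos} give
\[
 \frac1L\sum_{s_j\in I}\big(2\ell(s_j)L\bar w_j-1\big)\to\int_I2\ell N\rd s-\nu(I)=0 .
\]
So $\log(1/P_j)=2\ell(s_j)L+o(L)$ for all but $o(L)$ indices. For these, \eqref{eq:thouless} gives the estimate for $d_j$.

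By Theorem \ref{thm:GIG} the ratios $\theta_j/\log(1/P_j)$ are conditionally independent. Their conditional laws tend to the uniform law on $[-\frac12,\frac12]$, since $\max_{s_j\in I}P_j\to0$. The remaining assertions follow from the law of large numbers and \eqref{eq:dos}.
\end{proof}

\subsection{Interior Estimates}

Choose $A>0$ with $A+U-\ell>0$ on $I$, and let
\[
 M(z)=\sup_y\;\max\big(K(z,y),K(y,z)\big)\,e^{A|y-z|+(y-z)^2/4T}.
\]
This process is stationary, and its supremum over a unit interval has all moments. Hence, with probability tending to one, $M\le L$ on $[0,L]$. Also $\int_x^yM\le C(y-x)+o(L)$ uniformly for $0\le x\le y\le L$. By Fischer's inequality, a minor of $K$ is at most the product of the values of $M$ at its row indices.

We first separate the two factors of $\Pi$, and make the bound uniform in the endpoint.

\begin{lemma}\label{lem:unif}
Uniformly for $x\in[0,L]$ and $s\in I$, both $D_{xL}(x,L;-e^{-s})$ and $D_{xL}(L,x;-e^{-s})$ are at most $\exp\big((L-x)(U-\ell)(s)+o(L)\big)$.
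\end{lemma}

\begin{proof}
By monotonicity we may fix $s$. Put $v=e^{-s}$ and
\[
 S_{ab}=1+\sum_{n\ge1}v^n\int_{a<z_1<\dots<z_n<b}\ \sup_{y\ge b}\;e^{A(y-z_1)}K[z_1,\dots,z_n;z_2,\dots,z_n,y]\rd\z .
\]
Let $\tilde S_{ab}$ be the same quantity for the transposed kernel. It has the same law. Fischer's inequality gives
\[
 1\le S_{ab}\le e^{v\int_a^bM},\qquad S_{ab}\le S_{ac}S_{cb},\qquad D_{ab}(a,b;-v)\le M(a)e^{-A(b-a)}S_{ab}.
\]
By the subadditive ergodic theorem there is a constant $\sigma\ge0$ such that $\log S_{xL}$ and $\log\tilde S_{xL}$ both equal $\sigma(L-x)+o(L)$, uniformly in $x$. It remains to show that $\sigma\le A+U(s)-\ell(s)$. We may assume that $\sigma>0$.

Let $m$ be a large integer, and put $\kappa=1/m$ and $G=\kappa^{1/4}\sqrt L$. Take the $m$ left grid points $(\kappa+i\kappa^2)L$, $1\le i\le m$, and their $m$ mirror images about $L/2$. Call a grid point $y$ \emph{covered} by $\z$ if each of $(y-G,y)$ and $(y,y+G)$ contains at least two points of $\z$.

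We discard two kinds of configuration from $S_{0L}$. Those with no point in $[0,\kappa L]$ contribute $S_{\kappa L,L}$, which is negligible because $\sigma>0$. Now suppose that $z_1\le\kappa L$ and that at least $m/2$ grid points are not covered. With $z_{n+1}=L$ we then have
\[
 \sum_i(z_{i+1}-z_i)^2\ge\frac m2\Big(\frac G2\Big)^2=\frac{L}{8\sqrt\kappa}.
\]
These configurations contribute at most $\exp\big(v\int_0^LM-L/(32T\sqrt\kappa)\big)$, which is negligible for large $m$. We do the same for $\tilde S_{0L}$. Any two remaining configurations cover a common left grid point $y$ and a common right grid point $y'$.

Suppose that $\z$ covers $y$ and $y'$, and let $z_k<\dots<z_l$ be its points in $(y,y')$. By Fischer's inequality its integrand in $S_{0L}$ is at most
\[
 e^{AL}\,K[z_k,\dots,z_{l-1};z_{k+1},\dots,z_l]\prod_{i<k}M(z_i)\prod_{i\ge l}M(z_i).
\]
Use Lemma \ref{lem:mono} to move the first row index from $z_k$ to $y$, and the last column index from $z_l$ to $y'$. By \eqref{eq:growth} this costs a factor
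\[
 \frac{K(z_k,z_{k+1})}{K(y,z_{k+1})}\cdot\frac{K(z_{l-1},z_l)}{K(z_{l-1},y')}\le e^{G^2/T+o(L)} .
\]
By \eqref{eq:pos}, summing over $z_{k+1},\dots,z_{l-1}$ now gives at most $D_{yy'}(y,y';-v)$. The other points lie within $3\kappa L$ of the ends and contribute a factor $e^{C\kappa L+o(L)}$. Therefore
\[
 S_{0L}\tilde S_{0L}\le e^{2AL+C\sqrt\kappa L+o(L)}\max_{y,y'}\Pi_{yy'}(s),
\]
with $C$ independent of $\kappa$. Apply Proposition \ref{prop:rate} to these $m^2$ intervals and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:interior}
Uniformly for $x\in[0,L]$ and $s\in I$, with $u=-e^{-s}$,
\begin{align*}
 |D_{0L}(x,L;u)|+|D_{0L}(L,x;u)|&\le e^{LU(s)-\ell(s)(L-x)+o(L)},\\
 |D_{0L}(x,0;u)|+|D_{0L}(0,x;u)|&\le e^{LU(s)-\ell(s)x+o(L)} .
\end{align*}
\end{lemma}

\begin{proof}
By transposition and reflection it suffices to treat $D_{0L}(x,L;u)$. In its series, sum first over the points to the left of $x$. This gives
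\[
 D_{0L}(x,L;u)=\sum_{n\ge0}|u|^n\int_{x<z_1<\dots<z_n<L}K[x,\z;\z,L]\,\hat D_\z(u)\rd\z ,
\]
where $\hat D_\z$ is the Fredholm determinant on $[0,x]$ of the Schur complement $\hat K$ of the block $(x,\z;\z,L)$. By Lemma \ref{lem:TN}, the eigenvalues of $K$ and $\hat K$ on $[0,x]$ satisfy
\[
 \sum_k|\lambda_k-\hat\lambda_k|=\int_0^x(K-\hat K)(y,y)\rd y .
\]
Fix $\eta,\kappa>0$. The part of this integral over $y>x-\kappa L$ is at most $C\kappa L+o(L)$. Let $\Delta_\z$ be the rest, so that $0\le\Delta_\z\le CL$. The Lipschitz property of $\Lambda_\eta$ and \eqref{eq:Lam} give
\[
 |\hat D_\z(u)|\le e^{xU_\eta(s)+C_\eta\kappa L+o(L)}\big(1+\Delta_\z e^{C_\eta L}\big),
\]
uniformly in $x$, $s$ and $\z$.

For $y\le x-\kappa L$, expanding along the first row shows that
\begin{align*}
 K[x,\z;\z,L]\,(K-\hat K)(y,y)&=K(y,y)K[x,\z;\z,L]-K[y,x,\z;y,\z,L]\\
 &\le(n+1)e^{-\kappa^2L^2/4T}M(y)M(x)\prod_iM(z_i).
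\end{align*}
The terms containing $\Delta_\z$ therefore sum to at most $e^{C_\eta L-\kappa^2L^2/4T}$. By \eqref{eq:pos} the other terms sum to at most
\[
 e^{xU_\eta(s)+C_\eta\kappa L+o(L)}D_{xL}(x,L;u).
\]
Apply Lemma \ref{lem:unif}, and let $\kappa\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only part (a) remains. Let $j$ satisfy the estimates of Proposition \ref{prop:ends}, and write $\ell=\ell(s_j)$. By \eqref{eq:res} and Lemma \ref{lem:interior}, uniformly in $x$,
\begin{align}
 |\psi_j(x)\varphi_j(L)|+|\psi_j(L)\varphi_j(x)|&\le e^{-\ell(L-x)+o(L)},\label{eq:right}\\
 |\psi_j(x)\varphi_j(0)|+|\psi_j(0)\varphi_j(x)|&\le e^{-\ell x+o(L)}.\label{eq:left}
\end{align}
Our normalisation gives $\psi_j(L)=\varphi_j(L)=(w_j^+)^{1/2}=e^{-\ell(L-x_j)+o(L)}$. So \eqref{eq:right} bounds $|\psi_j(x)|$ and $|\varphi_j(x)|$ by $e^{-\ell(x_j-x)+o(L)}$.

At $x=0$ their product is $w_j^-=e^{-2\ell x_j+o(L)}$, so each of them equals $e^{-\ell x_j+o(L)}$. Substituting this in \eqref{eq:left} bounds $|\psi_j(x)|$ and $|\varphi_j(x)|$ by $e^{-\ell(x-x_j)+o(L)}$. The two bounds together give the upper estimate, and the values found at $0$ and $L$ give the lower one.
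\end{proof}

\end{document}
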